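# Groups without the invariant translation approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group has Roe's invariant translation approximation property if every translation-invariant operator in its uniform Roe algebra lies in its reduced C\*-algebra. It has been conjectured that all countable groups have this property. We disprove the conjecture by showing that the invariant part of the uniform Roe algebra can be nonseparable. The group can be residually finite with the Haagerup property, or torsion-free and finitely presented. We also construct invariant quasi-local operators that are not band-dominated.

## 1. Introduction

Let $\Gamma$ be an infinite finitely generated group with a left-invariant word metric, and let $\lambda$ be its left regular representation. Write $P_A$ for the projection of $\ell^2\Gamma$ onto $\ell^2A$.

An operator $T$ has *propagation at most $R$* if $P_ATP_B=0$ whenever $d(A,B)>R$. Norm limits of finite-propagation operators are called *band-dominated*, and they form the uniform Roe algebra $C_u^*(\Gamma)$. An operator is *quasi-local* if $\sup_{d(A,B)>R}\|P_ATP_B\|\to0$ as $R\to\infty$. These operators form a C\*-algebra $C^*_{ql}(\Gamma)$. A *ghost* is an operator whose matrix entries vanish at infinity.

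Call $T$ *invariant* if it commutes with $\lambda(\Gamma)$, and denote the invariant part of an algebra by a superscript $\Gamma$. The invariant finite-propagation operators are the finite linear combinations of right translations. Their closure is the reduced C\*-algebra, so
$$C_r^*(\Gamma)\subseteq C_u^*(\Gamma)^\Gamma\subseteq C_{ql}^*(\Gamma)^\Gamma. \tag{1}$$
The group has the *invariant translation approximation property* (ITAP) if the first inclusion is an equality [R1].

This is the constant-coefficient question of limit operator theory. The *limit operators* of $T$ are the weak limits $T_\omega=\lim_{g\to\omega}\lambda_g^*T\lambda_g$ along free ultrafilters on $\Gamma$. They decide Fredholmness when $\Gamma$ has property A [R2, ŠW]. Guo, Qian and Wang [GQW] showed that in general they decide invertibility modulo ghosts, in both $C_u^*$ and $C_{ql}^*$. The invariant operators are exactly those equal to all their limit operators. ITAP says that the band-dominated ones are just the expected convolution operators.

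### Previous results

Roe [R1] introduced ITAP and proved it for amenable groups and finitely generated free groups. Zacharias [Z] proved it for all groups with the Haagerup–Kraus approximation property (AP). He also showed that, for exact groups, a stronger version with operator space coefficients is equivalent to AP. That version therefore fails for $SL_3(\mathbb Z)$, by Lafforgue and de la Salle [LS]. Permanence properties were established in [UZ]. Katsura and Uuye [KU] record the conjecture that every countable group has ITAP. To my knowledge no counterexample was known.

Without invariance, Ozawa [Oz] proved that $C_u^*\ne C_{ql}^*$ for spaces containing expanders. Fu, Li and Zhang [FLZ] recently showed that equality characterizes property A. These statements do not decide the second inclusion in (1).

### New results

**Theorem A.** *There is a finitely generated group $\Gamma$ such that $C_u^*(\Gamma)^\Gamma$ is nonseparable. In particular, $\Gamma$ does not have ITAP. One can choose $\Gamma$ to be either*

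1. *torsion-free and finitely presented, or*
2. *residually finite with the Haagerup property.*

**Theorem B.** *There is a finitely presented group $\Lambda$ with injective \*-homomorphisms*
$$\ell^\infty\hookrightarrow C_u^*(\Lambda)^\Lambda,\qquad \prod_nM_n(\mathbb C)\hookrightarrow C_{ql}^*(\Lambda)^\Lambda .$$
*Both inclusions in (1) are strict for $\Lambda$, and $K_0(C_r^*(\Lambda))\to K_0(C_u^*(\Lambda)^\Lambda)$ has uncountable cokernel.*

The groups in Theorem A(2) satisfy the Baum–Connes conjecture with coefficients [HK]. The phenomenon is thus distinct from the counterexamples to that conjecture in [HLS, OAI]. Section 7 treats limit operators and explains why the method cannot reach exact groups. The case of $SL_3(\mathbb Z)$ is not settled here.

### The idea

We use graphical small cancellation groups whose relators are very deep covers of fixed graphs. A ghost on the sequence of relators is copied onto every translate of every relator, and the copies are added up. The sum is invariant, but each vertex lies in infinitely many relators.

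The main point is that all the relators become pairwise disjoint after a few vertices are deleted from each. The number deleted does not depend on the depth of the cover, so the ghost barely notices the deletion. The deletion depends on a base point, and it therefore produces finite-propagation approximations that are not invariant.

Groups of this kind come from Arzhantseva–Osajda [AO] and Osajda [Os1, Os2]. The use of functional calculus and large girth to produce ghosts follows [HLS, W, RW].

## 2. The groups

### Base graphs

Let $G_k$ be the Cayley graph of $SL_2(\mathbb Z/3^k)$ for the generators $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. These graphs are connected and 4-regular, and $G_l\to G_k$ is a normal cover for $l\ge k$.

They are expanders by Selberg's theorem (see [Lu]), so their diameters are $O(k)$. The two matrices generate a free group over $\mathbb Z$, and a word of length $t$ has entries of size at most $3^t$. Hence the girths grow at least linearly in $k$.

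Choose a computable subsequence $\Theta_n=G_{k_n}$, $n\ge1$, along which $\lfloor \operatorname{girth}(\Theta_n)/24\rfloor$ exceeds 1 and strictly increases. Put
$$m_n=|\Theta_n|,\qquad L_n=\lceil \operatorname{girth}(\Theta_n)/24\rceil,\qquad b_n=4^{2L_n}.$$

A *labelling* by a set $S$ assigns letters of $S^{\pm1}$ to oriented edges, with inverse letters on opposite orientations. A path is *reduced* if it does not backtrack. A labelling is reduced if reduced paths carry reduced words. Since the degrees and the ratios of diameter to girth are bounded, Osajda's theorem gives the following.

**(O)** [Os1, Theorem 2.7 and Remark 2.8] *There is a computable reduced labelling of $\bigsqcup_n\Theta_n$ by a finite set $S$ such that the label of a reduced path of length at least $L_n$ in $\Theta_n$ occurs on no other path in $\bigsqcup_m\Theta_m$.*

### Covers and relators

Let $X_n\to\Theta_n$ be connected normal covers, finite or infinite, with the induced labellings. Define
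$$\Gamma=\langle S\mid \text{labels of closed paths in }X_1,X_2,\dots\rangle, \tag{2}$$
and let $\mathcal C$ be its Cayley graph. By (O) and normality:

**(∗)** *If a reduced path $p$ of length at least $L_n$ in $X_n$ has the same label as a path $q$ in $X_m$, then $m=n$ and a deck transformation takes $q$ to $p$.*

A *piece* is a path in $\bigsqcup X_n$ whose label also occurs on a path that is not its image under any label-preserving automorphism. By (∗), reduced pieces in $X_n$ have length at most $L_n-1<\operatorname{girth}(X_n)/24$. So the graphical small cancellation condition $Gr'(1/24)$ holds. We use two standard consequences.

**(C)** [GS, Lemma 2.15] *Every label-preserving graph map $X_n\to\mathcal C$ is an isometric embedding with convex image.*

**(D)** [GS, Lemma 2.4] *Every closed path in $\mathcal C$ bounds a van Kampen diagram whose faces are labelled by simple closed paths of the $X_n$ and whose interior arcs are pieces. In particular, an interior arc on a face $\Pi$ has length less than $|\partial\Pi|/24$.*

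Call the diagrams in (D) *reduced*. Call a map as in (C) a *chart*, and its image a *relator of type $n$*. A chart is determined by the image of one vertex. Let $\mathcal R_n$ be the set of relators of type $n$. The group $\Gamma$ permutes it by left translation.

**Lemma 2.1.**

1. *A relator of type $n$ shares no reduced path of length $L_n$ with another relator.*
2. *Two charts with the same image $Y$ have the same type $n$ and differ by a deck transformation. Thus $Y$ has a canonical projection to $\Theta_n$, and its stabilizer embeds in the deck group.*
3. *Every vertex lies in at most $m_n$ relators of type $n$.*

*Proof.* Suppose the images of charts $\phi$ and $\psi$, with $\phi$ of type $n$, share a reduced path of length $L_n$. By (∗), $\psi$ has type $n$, and there is a deck transformation $\delta$ such that $\psi$ and $\phi\delta$ agree at a vertex. Hence $\psi=\phi\delta$. This proves (1) and (2). By normality, a relator of type $n$ through $v$ is determined by the image of $v$ in $\Theta_n$. This proves (3). ∎

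## 3. Making the relators disjoint

Fix a spanning tree of $\mathcal C$ in which the path $\gamma_v$ from $1$ to each vertex $v$ is a geodesic of $\mathcal C$. A vertex $a$ of a relator $Y$ is an *entry vertex* if $\gamma_a$ meets $Y$ only at $a$.

The next lemma is a variant of Strebel's description of geodesic bigons (see [GS, §2]). What matters is that the bound does not depend on the covers.

**Lemma 3.1.** *Any two entry vertices of $Y\in\mathcal R_n$ are at distance less than $L_n$.*

*Proof.* Let $a\ne b$ be entry vertices, and let $o$ be the last common vertex of $\gamma_a$ and $\gamma_b$. Then $o\notin Y$. Let $\alpha$ and $\beta$ be the tree paths from $o$ to $a$ and $b$.

Consider reduced diagrams that are homeomorphic to a disc and have boundary $\alpha\sigma\beta^{-1}$, where $\sigma$ maps to some path in $Y$. They exist by (D): if $\sigma$ is a simple path in $Y$ from $a$ to $b$, then $\alpha\sigma\beta^{-1}$ is a simple closed path in $\mathcal C$. Choose such a diagram $D$ with the fewest faces. By (C), the boundary of each face $\Pi$ is a simple cycle that maps injectively into a relator $Y_\Pi$.

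*Step 1: if $\Pi$ has an edge on $\sigma$, then $Y_\Pi\ne Y$.* Suppose $Y_\Pi=Y$. Then $\partial\Pi$ meets $\partial D$ only in $\sigma$, and it does so in at least two vertices. So $\partial\Pi$ contains an arc that has distinct endpoints on $\sigma$ and is otherwise interior to $D$. Cut along this arc and keep the part containing $o$. This is a diagram of the same kind with fewer faces, a contradiction.

*Step 2: Euler's formula.* The *nodes* of $D$ are $o,a,b$ and all vertices of degree at least 3. They divide the boundary of each face into *sides*. A side is *long* if it lies in $\alpha$ or $\beta$, and *short* otherwise. A long side of $\Pi$ is geodesic, so its length is at most $|\partial\Pi|/2$. A short side has length less than $|\partial\Pi|/24$. For interior sides this is (D). For sides on $\sigma$ it follows from Step 1 and Lemma 2.1(1), applied to $Y_\Pi$.

Give boundary nodes weight $1/2$ and interior nodes weight $1/3$. Let $\kappa(\Pi)$ be 2 minus the total weight of the nodes on $\Pi$. Euler's formula says that twice the number of faces equals $2+\sum_v(\deg v-2)$. An interior node lies on $\deg v$ faces and a boundary node on $\deg v-1$ faces. Therefore, summing over nodes,
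$$\sum_\Pi\kappa(\Pi)=2+\frac23\sum_{v\text{ interior}}(\deg v-3)+\frac12\sum_{v\text{ boundary}}(\deg v-3)\ \ge\ \frac12, \tag{3}$$
because only the nodes $o,a,b$ can have degree 2.

*Step 3: the faces.* Two long sides of one face can share a node only if that node has degree 2, and then the node is $o$. So every face falls under one of three cases.

- It has at most one long side. Then it has more than 12 short sides, and $\kappa<0$.
- It has two disjoint long sides. Then it has at least four nodes on $\alpha\cup\beta$, and $\kappa\le0$.
- It has two long sides meeting at $o$. Then it has at least three nodes on $\alpha\cup\beta$, and $\kappa\le1/2$. There is at most one such face.

A node outside $\alpha\cup\beta$ would make the bound strict for a face containing it, contradicting (3). Hence $\sigma$ is a single side. By Step 1 and Lemma 2.1(1), applied to $Y$, we get $|\sigma|<L_n$. ∎

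For $Y\in\mathcal R_n$ define its *core*
$$Y^\circ=\{v\in Y:\ |\gamma_v|\ge L_n\text{ and the last }L_n\text{ edges of }\gamma_v\text{ lie in }Y\}.$$

**Proposition 3.2.** *The cores of all relators, of all types, are pairwise disjoint. For $Y\in\mathcal R_n$, the set $Y\setminus Y^\circ$ lies within distance $2L_n-2$ of any entry vertex. In particular, $|Y\setminus Y^\circ|\le b_n$.*

*Proof.* Suppose $v$ lies in the cores of $Y\in\mathcal R_n$ and $Y'\in\mathcal R_m$, with $L_n\le L_m$. The last $L_n$ edges of $\gamma_v$ lie in both relators, so $Y=Y'$ by Lemma 2.1(1).

Now let $v\in Y\setminus Y^\circ$. The first vertex $a$ of $\gamma_v$ in $Y$ is an entry vertex. By convexity the rest of $\gamma_v$ lies in $Y$, so $d(a,v)\le L_n-1$. Lemma 3.1 gives the distance bound. The cardinality bound follows because $Y$ is 4-regular and isometrically embedded. ∎

## 4. Uncountably many invariant band-dominated operators

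Let $N_n$ be the least even integer such that
$$N_n\ge32b_n\qquad\text{and}\qquad 2m_n\sqrt{b_n}\,(25/27)^{N_n/4}\le2^{-n-3}. \tag{4}$$
This computable sequence depends only on the base graphs.

**Theorem 4.1.** *Suppose each cover $X_n\to\Theta_n$ has amenable deck group and $\operatorname{girth}(X_n)>N_n$. Then the group (2) admits a linear map $\Psi:\ell^\infty\to C_u^*(\Gamma)^\Gamma$ with*
$$\tfrac34\|a\|_\infty\le\|\Psi(a)\|\le\tfrac98\|a\|_\infty .$$
*In particular, $C_u^*(\Gamma)^\Gamma$ is nonseparable.*

*Proof.* By Lemma 2.1(3), the restriction map
$$J_n:\ell^2\Gamma\to\bigoplus_{Y\in\mathcal R_n}\ell^2Y$$
has norm at most $\sqrt{m_n}$. For a bounded family $B_Y\in B(\ell^2Y)$ we can therefore define $\sum_YB_Y=J_n^*(\bigoplus_Y B_Y)J_n$, and
$$\Big\|\sum_{Y\in\mathcal R_n}B_Y\Big\|\le m_n\sup_Y\|B_Y\|. \tag{5}$$

Let $M_Y$ be the adjacency operator of the graph $Y$, divided by 4. Fix a continuous $f:[-1,1]\to[0,1]$ that vanishes on $[-1,9/10]$ and has $f(1)=1$. An amenable group acts freely on $Y$ with finite quotient, so $Y$ has Følner sets. Thus $1$ is in the spectrum of $M_Y$, and $\|f(M_Y)\|=1$.

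*Passing to cores costs little.* Let $Y\in\mathcal R_n$ and $v\in Y$. Closed walks of length $N_n$ in $Y$ lift to closed walks in the 4-regular tree. The normalized adjacency operator of that tree has norm $\sqrt3/2$. Since $f(t)^2\le(10t/9)^{N_n}$ on $[-1,1]$,
$$\|f(M_Y)\delta_v\|^2\le(10/9)^{N_n}\langle M_Y^{N_n}\delta_v,\delta_v\rangle\le(25/27)^{N_n/2}.$$
Bound the operator norm by the Hilbert–Schmidt norm and use Proposition 3.2 and (4). This gives
$$\|f(M_Y)-P_{Y^\circ}f(M_Y)P_{Y^\circ}\|\le2\|f(M_Y)P_{Y\setminus Y^\circ}\|\le 2^{-n-3}/m_n. \tag{6}$$

Define
$$T_n=\sum_{Y\in\mathcal R_n}f(M_Y),\qquad T_n^\circ=\sum_{Y\in\mathcal R_n}P_{Y^\circ}f(M_Y)P_{Y^\circ}.$$
The operator $T_n$ is invariant, because translations permute the graphs $Y$. By (5) and (6), $\|T_n-T_n^\circ\|\le2^{-n-3}$. Since the cores are disjoint, the $T_n^\circ$ are supported on mutually orthogonal subspaces, and $15/16\le\|T_n^\circ\|\le1$.

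*The map $\Psi$.* For $a\in\ell^\infty$ put
$$\Psi(a)=\sum_na_nT_n=\sum_na_nT_n^\circ+\sum_na_n(T_n-T_n^\circ). \tag{7}$$
The first series on the right converges strongly, and its norm lies between $\frac{15}{16}\|a\|_\infty$ and $\|a\|_\infty$. The second converges in norm, and its norm is at most $\frac18\|a\|_\infty$. This proves the stated bounds. As a strong limit of invariant operators, $\Psi(a)$ is invariant.

*$\Psi(a)$ is band-dominated.* Let $p$ be a polynomial with $|f-p|\le\varepsilon$ on $[-1,1]$. The operator
$$\sum_na_n\sum_{Y\in\mathcal R_n}P_{Y^\circ}\,p(M_Y)\,P_{Y^\circ}$$
has propagation at most $\deg p$. Because the cores are disjoint, it is within $\varepsilon\|a\|_\infty$ of $\sum_n a_nT_n^\circ$. So the first series on the right of (7) lies in $C_u^*(\Gamma)$. In particular, each $T_n^\circ$ does.

By (5), each $T_n$ is within $m_n\varepsilon$ of $\sum_{Y\in\mathcal R_n}p(M_Y)$, so $T_n\in C_u^*(\Gamma)$. The norm-convergent second series in (7) therefore lies in $C_u^*(\Gamma)$ too. ∎

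Suitable covers are easy to find. The *homology cover* of a connected graph, over $\mathbb Z$ or $\mathbb Z/2$, corresponds to the kernel of $\pi_1\to H_1$. This subgroup is characteristic, so iterated homology covers are normal. Each step strictly increases the girth. Indeed, a simple cycle upstairs projects to a cyclically reduced null-homologous closed path, which cannot be a simple cycle.

Iterating the mod 2 homology cover $N_n$ times thus gives finite covers to which Theorem 4.1 applies. As $C_r^*(\Gamma)$ is separable, **this already disproves the conjecture.**

## 5. Proof of Theorem A

We first record that the phenomenon passes to overgroups (compare [UZ]).

**Lemma 5.1.** *If $\Gamma\le\Lambda$ are finitely generated, there is a normal injective \*-homomorphism $B(\ell^2\Gamma)\to B(\ell^2\Lambda)$ that preserves invariance, band-domination and quasi-locality.*

*Proof.* Choose left coset representatives $t$ and send $T$ to $\bigoplus_t\lambda_tT\lambda_t^*$ on $\bigoplus_t\ell^2(t\Gamma)$. For invariant $T$ the result is independent of the representatives, and so is $\Lambda$-invariant. The other two properties are preserved because $d_\Lambda\le Cd_\Gamma$ on $\Gamma$ for some constant $C$. ∎

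### 5.1. Torsion-free and finitely presented

Let $X_n$ correspond to the $N_n$-th derived subgroup of $\pi_1(\Theta_n)$. Its girth exceeds $N_n$. Its deck group is free solvable, hence amenable and torsion-free. So Theorem 4.1 applies.

We claim that, with integer coefficients,
$$H_1(\mathcal C)=\bigoplus_YH_1(Y), \tag{8}$$
where $Y$ runs over all relators. The summands generate, by the presentation (2). Suppose that a nonempty finite family of nonzero cycles $z_Y\in H_1(Y)$ has sum zero. Let $V_Y$ be the vertex set of the support of $z_Y$.

If $Y$ has type $n$, then $|V_Y|\ge\operatorname{girth}(X_n)>2b_n$. Hence $|V_Y\cap Y^\circ|>|V_Y\setminus Y^\circ|$. On the other hand, each vertex of $V_Y\cap Y^\circ$ lies in another $V_{Y'}$, and so in $V_{Y'}\setminus (Y')^\circ$. Disjointness of the cores gives
$$\sum_Y|V_Y\cap Y^\circ|\le\sum_Y|V_Y\setminus Y^\circ|.$$
This contradiction proves (8).

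Let $F\le\Gamma$ be finite. By Lemma 2.1(2), $F$ permutes the relators freely. By (8),
$$0\to H_1(\mathcal C)\to C_1(\mathcal C)\to C_0(\mathcal C)\to\mathbb Z\to0$$
is then a free $\mathbb ZF$-resolution of finite length. Nontrivial finite groups have infinite cohomological dimension, so $F$ is trivial.

Finally, the presentation (2) is recursively enumerable, since the labelling and the sequence $N_n$ are computable. By the torsion-preserving form of Higman's embedding theorem [Ch], every finitely generated, recursively presented torsion-free group embeds in a finitely presented torsion-free group. Lemma 5.1 now proves Theorem A(1).

### 5.2. Residual finiteness

For part (2), let $X_n$ be the mod 2 homology cover of a finite normal cover $Z_n\to\Theta_n$ of girth $r_n>N_n$. Theorem 4.1 applies to every such choice. We choose the $Z_n$ by Osajda's induction [Os2].

For any such choice, the group $\Gamma_n=\langle S\mid X_1,\dots,X_n\rangle$ is hyperbolic and acts geometrically on a CAT(0) cube complex [Os2, Lemma 2.3]. It is therefore residually finite [Ag]. Choose a finite-index normal subgroup $K_n$ of the free group $F(S)$ that contains the relations of $\Gamma_n$, but no word of length at most $n$ that is nontrivial in $\Gamma_n$.

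To obtain $Z_{n+1}$, take the cover given by the kernel of
$$\pi_1(\Theta_{n+1})\to F(S)/(K_1\cap\dots\cap K_n),$$
and follow it by enough mod 2 homology covers. Then every $K_n$ contains all relations of $\Gamma$. A word of length at most $n$ that is nontrivial in $\Gamma$ survives in $F(S)/K_n$. So $\Gamma$ is residually finite.

### 5.3. The Haagerup property

We use the walls of [AO, Os1] for the group of §5.2. Proposition 3.2 gives a short proof that they define a proper function.

A *wall* of $X_n$ is the preimage of an edge of $Z_n$. Deck transformations permute the walls, so each relator has well-defined walls, compatibly with translation. We need three facts (compare [AGS]).

- **(W1)** A closed path in $X_n$ crosses each wall an even number of times.
- **(W2)** A reduced path of length less than $r_n$ crosses each wall at most once.
- **(W3)** A geodesic of length $\ell$ crosses at least $\min(\ell,r_n)$ walls an odd number of times.

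The first two are immediate. For (W3), let $E$ be the set of edges of $Z_n$ that the projected geodesic crosses an odd number of times. If $|E|<r_n$, then $E$ is a forest whose mod 2 boundary is the sum of the two projected endpoints. So $E$ is a path between them, possibly empty. It is homologous mod 2 to the projected geodesic, and hence lifts to a path with the same endpoints as the geodesic. Thus $\ell\le|E|$.

Form a bipartite graph $\mathcal G$ whose vertices are the edges $e$ of $\mathcal C$ and the pairs $(Y,w)$, where $w$ is a wall of the relator $Y$. Join $e$ to $(Y,w)$ when $e\in w$. The components of $\mathcal G$ give a $\Gamma$-invariant partition of the edges of $\mathcal C$ into *classes*.

Each class meets each relator in a union of walls. By (W1) and the presentation (2), every closed path in $\mathcal C$ crosses each class an even number of times. Let $c(g)$ be the finite set of classes crossed an odd number of times by a path from $1$ to $g$, and put $\psi(g)=|c(g)|$. Then
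$$\psi(g^{-1}h)=\|1_{c(g)}-1_{c(h)}\|_2^2,$$
so $\psi$ is conditionally negative definite. It remains to show that $\psi$ is proper.

Say that $Y$ *owns* an edge of $Y$ if both its endpoints lie in $Y^\circ$. Each edge has at most one owner. For $e\in w$, direct the corresponding edge of $\mathcal G$ from $e$ to $(Y,w)$ if $Y$ owns $e$, and in the opposite direction otherwise.

A relator of type $n$ contains at most $4b_n$ edges that it does not own. By Proposition 3.2, any two of them lie on a reduced path in the relator of length less than $4L_n<r_n$. By (W2) they lie in different walls. So every vertex of $\mathcal G$ has out-degree at most one. It follows that each component contains at most one sink.

Fix $g$. Replace each owned edge of $\gamma_g$ by its out-neighbour, keep the ownerless edges, and add the resulting vertices of $\mathcal G$ formally mod 2. Call the support of this sum $\Sigma$. The classes in $c(g)$ correspond to the components that meet $\Sigma$ in an odd number of points. Therefore
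$$\psi(g)\ge\#\{\text{sinks in }\Sigma\}-\#\{\text{non-sinks in }\Sigma\}. \tag{9}$$

Each ownerless edge of $\gamma_g$ contributes 1 to the right side. Suppose $Y\in\mathcal R_n$ owns an edge of $\gamma_g$. By convexity, $\gamma_g\cap Y$ is a geodesic segment starting at an entry vertex. Let $\ell$ be its length.

- Suppose $\ell<r_n/2$. Then $\ell+2L_n<r_n$. By (W2) and Proposition 3.2, the edges of the segment owned by $Y$ lie in distinct walls, and $Y$ owns every edge of these walls. So $Y$ contributes exactly the number of edges of $\gamma_g$ that it owns.
- Suppose $\ell\ge r_n/2$. At most $4b_n$ pairs $(Y,w)$ are non-sinks. By (W3) and (4), $Y$ contributes at least $r_n/2-8b_n\ge r_n/4$.

Now let $\psi(g)\le M$. By (9), all but at most $M$ edges of $\gamma_g$ lie in a union of at most $M$ relators, each with $r_n\le4M$. Only finitely many $n$ satisfy this inequality, and each $X_n$ is finite. So $|g|$ is bounded in terms of $M$. Thus $\psi$ is proper, and Theorem A is proved. ∎

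## 6. Proof of Theorem B

Take $X_n=G_{l_n}$, where $l_n\ge k_n$ is least such that
$$\big(n\,m_nb_n/|X_n|\big)^{1/2}\le2^{-n-2}. \tag{10}$$
The group $\Gamma$ in (2) is recursively presented, so it embeds in a finitely presented group $\Lambda$. By Lemma 5.1 it suffices to construct the two embeddings for $\Gamma$.

**Expansion.** Let $q_n$ be the projection of $\ell^2X_n$ onto the constants. By the uniform spectral gap, for every $\delta>0$ a single polynomial in the adjacency operator approximates all the $q_n$ within $\delta$. Let $R_\delta$ be its degree. Since $\|P_Aq_nP_B\|=\sqrt{|A||B|}/|X_n|$,
$$A,B\subseteq X_n,\quad d(A,B)>R_\delta\quad\Longrightarrow\quad\min(|A|,|B|)\le\delta|X_n|. \tag{11}$$

**Spread-out subspaces.** Following an idea of Ozawa [Oz], we use subspaces whose unit vectors have little mass on small sets. The number $m_n=8\cdot3^{3k_n-2}$ is divisible by $3^{n-1}$. Choose a map from the vertices of $\Theta_n$ to $(\mathbb Z/3)^{n-1}$ with fibres of equal size. Pull back the trivial character and the $n-1$ coordinate characters to functions $\chi_0,\dots,\chi_{n-1}$ on $X_n$. Let $E_n\subseteq\ell^2X_n$ be their span.

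The $\chi_i$ are orthogonal and have modulus one. The mean of $\chi_i\chi_j\overline{\chi_k\chi_l}$ vanishes unless $\{i,j\}=\{k,l\}$ as multisets. So a unit vector $\xi\in E_n$ has $\sum_x|\xi(x)|^4\le2/|X_n|$. By Cauchy–Schwarz,
$$\|\xi\|_\infty\le(n/|X_n|)^{1/2},\qquad \|P_A\xi\|\le(2|A|/|X_n|)^{1/4}. \tag{12}$$
Vectors $\xi\in E_n$ are fixed by deck transformations. By Lemma 2.1(2), each has a canonical copy $\xi_Y\in\ell^2Y$ for $Y\in\mathcal R_n$, and $\lambda_g\xi_Y=\xi_{gY}$.

**An equivariant isometry.** Put $H_n=\ell^2(\mathcal R_n)\otimes E_n$ and $H=\bigoplus_nH_n$, with $\Gamma$ acting by permuting relators. Define $W_n,W_n^\circ:H_n\to\ell^2\Gamma$ by
$$W_n(\delta_Y\otimes\xi)=\xi_Y,\qquad W_n^\circ(\delta_Y\otimes\xi)=P_{Y^\circ}\xi_Y .$$
By (12) and Proposition 3.2, $\|P_{Y\setminus Y^\circ}\xi_Y\|\le(nb_n/|X_n|)^{1/2}\|\xi\|$. Together with $\|J_n^*\|\le\sqrt{m_n}$ and (10), this gives
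$$\|W_n-W_n^\circ\|\le2^{-n-2}.$$

Since the cores are disjoint, the $W_n^\circ$ assemble into a contraction $W^\circ:H\to\ell^2\Gamma$ that is bounded below by $7/8$. Hence the $W_n$ assemble into a bounded equivariant operator $W$ that is bounded below by $1/2$. So $V=W(W^*W)^{-1/2}$ is an equivariant isometry.

Let $a=(a_n)\in\prod_nB(E_n)\cong\prod_nM_n(\mathbb C)$ act on $H$ as $\bigoplus_n1\otimes a_n$. Then $\Phi(a)=VaV^*$ is a normal injective \*-homomorphism into the invariant operators. The spectrum of $WW^*$ lies in $\{0\}\cup[1/4,\infty)$. With $h(0)=0$ and $h(t)=t^{-1/2}$ for $t\ge1/4$,
$$\Phi(a)=h(WW^*)\,(WaW^*)\,h(WW^*). \tag{13}$$

**Quasi-locality.** The difference
$$WaW^*-W^\circ a(W^\circ)^*=\sum_n\big(W_na_nW_n^*-W_n^\circ a_n(W_n^\circ)^*\big)$$
is a norm-convergent series whose $n$-th term has propagation at most $\operatorname{diam}X_n$. It is therefore band-dominated.

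The operator $W^\circ a(W^\circ)^*$ is the direct sum of the compressions to the cores $Y^\circ$ of the copies of $a_n$, extended by zero on $E_n^\perp$. By (11) and (12), for $A,B\subseteq\Gamma$ with $d(A,B)>R_\delta$,
$$\|P_AW^\circ a(W^\circ)^*P_B\|\le(2\delta)^{1/4}\|a\|.$$
So $WaW^*$ is quasi-local for every $a$, including $a=1$. By (13), $\Phi$ takes values in $C_{ql}^*(\Gamma)^\Gamma$.

**The copy of $\ell^\infty$.** Repeat the construction with $E_n$ replaced by the constants. For $a\in\ell^\infty$, the operator $W^\circ a(W^\circ)^*$ is now a direct sum of compressions of the $a_nq_n$. It is within $\delta\|a\|$ of an operator of propagation at most $R_\delta$. So $WaW^*$ is band-dominated, and (13) gives a normal injective \*-homomorphism $\Phi_0:\ell^\infty\to C_u^*(\Gamma)^\Gamma$.

**Conclusion.** Transfer $\Phi$ and $\Phi_0$ to $\Lambda$. The first inclusion in (1) is strict because $\ell^\infty$ is nonseparable. The second is strict because $\prod_nM_n(\mathbb C)$ does not embed, even non-unitally, in the uniform Roe algebra of any uniformly locally finite metric space [Oz, Theorem A].

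The functional $\tau(T)=\langle T\delta_1,\delta_1\rangle$ is a faithful normal trace on the invariant operators. The numbers $t_n=\tau(\Phi_0(1_{\{n\}}))$ are positive and summable. So the projections $\Phi_0(1_I)$, $I\subseteq\mathbb N$, have uncountably many distinct traces $\sum_{n\in I}t_n$. Hence $K_0(C_u^*(\Lambda)^\Lambda)$ is uncountable, whereas $K_0(C_r^*(\Lambda))$ is countable. ∎

## 7. Limit operators and property A

The criterion of [GQW] says that an operator in $C_u^*$ or $C_{ql}^*$ is invertible modulo ghosts exactly when its limit operators have uniformly bounded inverses. Theorem B shows that the quasi-local case does not reduce to the band-dominated case.

**Corollary 7.1.** *On the finitely presented group $\Lambda$ there is a quasi-local operator none of whose limit operators is band-dominated. It is not the sum of a band-dominated operator and a ghost.*

*Proof.* Take $T\in C_{ql}^*(\Lambda)^\Lambda\setminus C_u^*(\Lambda)$. All its limit operators equal $T$. Ghosts have zero limit operators, and limit operators of band-dominated operators are band-dominated [GQW, Proposition 5]. ∎

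Under property A, the uniform bound in the criterion is automatic [ŠW, GQW]. A simpler way of copying ghosts shows that, for groups, this hypothesis is necessary.

**Proposition 7.2.** *If a finitely generated group $\Gamma$ lacks property A, then some $T\in C_u^*(\Gamma)$ has only invertible limit operators but is not invertible modulo ghosts.*

*Proof.* By [RW] there is a noncompact ghost $Q\in C_u^*(\Gamma)$, which we may take to be positive. Choose finite sets $A_k$ tending to infinity with $\inf_k\|P_{A_k}QP_{A_k}\|>0$. Rescale these compressions to positive operators $Q_k$ of norm $1-1/k$. The $Q_k$ are uniformly approximable by operators of bounded propagation, and their entries tend uniformly to zero.

Let the sequence $k(j)$ take every value infinitely often. Choose $g_j$ so that $d(g_iA_{k(i)},g_jA_{k(j)})>i+j$ for $i\ne j$. Then $B=\sum_j\lambda_{g_j}Q_{k(j)}\lambda_{g_j}^*$ is band-dominated.

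A sufficiently distant ball of fixed radius meets at most one block. If $B_\omega\ne0$, then along $\omega$ the index $k(j)$ of this block is bounded, hence constant, and so is the relative position of the block. Thus every limit operator of $B$ is zero or a translate of some $Q_k$, and every $Q_k$ occurs. The limit operators of $T=1-B$ are therefore invertible, with inverses of unbounded norm. By the criterion above, $T$ is not invertible modulo ghosts. ∎

**The exact case.** Nonseparability cannot occur for exact groups, that is, groups with property A. Property A provides a sequence of Schur multipliers, each supported in a bounded neighbourhood of the diagonal, that converges pointwise in norm to the identity on $C_u^*(\Gamma)$. Each multiplier maps the invariant operators into a finite-dimensional space, so $C_u^*(\Gamma)^\Gamma$ is separable. Whether every exact group has ITAP is left open.

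## References

Statement numbers in [GS], [Os1] and [Os2] refer to the arXiv versions.

[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AGS] G. Arzhantseva, E. Guentner, J. Špakula, *Coarse non-amenability and coarse embeddings*, Geom. Funct. Anal. 22 (2012).

[AO] G. Arzhantseva, D. Osajda, *Graphical small cancellation groups with the Haagerup property*, preprint, 2014.

[Ch] M. Chiodo, *On torsion in finitely presented groups*, Groups Complex. Cryptol. 6 (2014).

[FLZ] B. Fu, K. Li, J. Zhang, *Quasi-locality and weak containment for Roe algebras*, arXiv:2611.21255.

[GQW] L. Guo, J. Qian, Q. Wang, *A nonstandard analysis approach to limit operators and Fredholmness in Roe-like algebras*, Bull. London Math. Soc. 58 (2026), e70534.

[GS] D. Gruber, A. Sisto, *Infinitely presented graphical small cancellation groups are acylindrically hyperbolic*, Ann. Inst. Fourier 68 (2018); arXiv:1408.4488.

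[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, Geom. Funct. Anal. 12 (2002).

[KU] T. Katsura, O. Uuye, *On the invariant uniform Roe algebra*, arXiv:1211.1501.

[LS] V. Lafforgue, M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. 160 (2011).

[Lu] A. Lubotzky, *Discrete Groups, Expanding Graphs and Invariant Measures*, Birkhäuser, 1994.

[OAI] OpenAI, *An irrational-trace counterexample to reduced Baum–Connes*, preprint, September 2026.

[Os1] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020); arXiv:1406.5015.

[Os2] D. Osajda, *Residually finite non-exact groups*, Geom. Funct. Anal. 28 (2018); arXiv:1703.03791.

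[Oz] N. Ozawa, *Embeddings of matrix algebras into uniform Roe algebras and quasi-local algebras*, arXiv:2310.03677.

[R1] J. Roe, *Lectures on Coarse Geometry*, Amer. Math. Soc., 2003.

[R2] J. Roe, *Band-dominated Fredholm operators on discrete groups*, Integral Equations Operator Theory 51 (2005).

[RW] J. Roe, R. Willett, *Ghostbusting and property A*, J. Funct. Anal. 266 (2014).

[ŠW] J. Špakula, R. Willett, *A metric approach to limit operators*, Trans. Amer. Math. Soc. 369 (2017).

[UZ] O. Uuye, J. Zacharias, *The Fubini product and its applications*, arXiv:1603.04527.

[W] R. Willett, *Property A and graphs with large girth*, J. Topol. Anal. 3 (2011).

[Z] J. Zacharias, *On the invariant translation approximation property for discrete groups*, Proc. Amer. Math. Soc. 134 (2006).
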